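\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[english]{babel}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}
\numberwithin{equation}{section}
\newcommand{\proof}{\noindent{\sc Proof.}\ }
\newcommand{\qed}{\hfill$\Box$\vskip.2cm}
\newcommand{\step}[2]{\smallskip{\bf Step #1.} {\it #2}}
\newcommand{\be}{\begin{equation}\label}
\newcommand{\ee}{\end{equation}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{{\cal L}}
\newcommand{\dr}{\,\frac{dr}{r}}

\begin{document}
\title{Blow-up profiles and mass collapse for the fully parabolic\\
Keller-Segel system in dimensions $n\ge 3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We prove an alternative for the singularities of arbitrary radial solutions of the fully parabolic
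Keller-Segel system, in a ball or in the whole space, in dimensions $n\ge3$.
If blow-up occurs at time $T$, then either the final density satisfies
$c|x|^{-2}\le u(x,T)\le C|x|^{-2}$, with convergence in $L^1$, or every continuation of the solution
carries a Dirac mass at the origin at all times $t>T$. Nothing is assumed about monotonicity or about the blow-up rate.

More generally, as long as no Dirac mass has formed, the bound $u\le C_0|x|^{-2}$ holds near the origin
with a constant $C_0$ that does not depend on the solution. Once a Dirac mass has formed, it never evaporates.
This yields a time-independent estimate for all global solutions. It also yields a criterion for blow-up and collapse
in terms of the concentration of the initial density, which applies even if no chemical is initially present.
The $|x|^{-2}$ law was known for radially decreasing solutions of the parabolic-elliptic approximation, where
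the maximum principle is available. Our substitute for that principle is a localized energy inequality.
\end{abstract}

\section{Introduction and main results}

Let $n\ge3$, $\tau>0$, $\kappa\ge0$, and let $\Omega$ be a ball $B_{R_\Omega}\subset\R^n$ or the whole space
(in which case $R_\Omega=\infty$). This paper deals with the Keller-Segel system
\be{KS}
\left\{\begin{array}{rcll}
u_t&=&\Delta u-\nabla\cdot(u\nabla v),& x\in\Omega,\ t>0,\\[1mm]
\tau v_t&=&\Delta v-\kappa v+u,& x\in\Omega,\ t>0,\\[1mm]
\partial_\nu u&=&\partial_\nu v\ =\ 0,& x\in\partial\Omega,\ t>0,\\[1mm]
(u,v)(x,0)&=&(u_0,v_0)(x),& x\in\Omega.
\end{array}\right.
\ee
Here $u$ is the density of a population of cells, and $v$ is the concentration of the attractant which they emit \cite{KS}.
Our standing hypothesis is
\be{data}
\begin{array}{l}
u_0\in BUC(\overline\Omega)\cap L^1(\Omega)\ \hbox{ and }\ v_0\in W^{1,\infty}(\Omega)\ \hbox{ are radially symmetric},\\[1mm]
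u_0\ge0,\qquad M:=\int_\Omega u_0>0.
\end{array}
\ee
We write $T\in(0,\infty]$ for the lifespan of the classical solution.
Finite-time blow-up was established in \cite{W13} for balls and in \cite{W20b} for $\R^n$, for data of low free energy;
see \cite{Miz,LZ} for refined energy criteria.
A question going back to \cite{Nan,CP} is what the singularity looks like, and in particular whether a positive
amount of mass collapses into a point.

For the parabolic-elliptic approximation $\tau=0$, much is known. Souplet and Winkler \cite{SW} proved that radially
decreasing solutions satisfy $u\le C|x|^{-2}$ up to time $T$, and they obtained the matching lower bound for the final profile under a
time monotonicity condition. The exact asymptotics of the profile were then studied in \cite{BZ,CS}.
Without radial monotonicity the upper bound may fail, either by a logarithmic factor \cite{NNZ} or through the formation of a
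Dirac mass \cite{HMV,CGMN}. A Dirac mass may also appear after the blow-up time \cite{Fl}.
All these works use the reduction of the radial problem to a scalar parabolic equation.

For $\tau>0$ there is no such reduction, and no comparison principle is available. The best general estimate that we know of
in the literature is that of \cite{W20a} (see also \cite{Fu}), namely $u\le C_\eta|x|^{-n(n-1)-\eta}$ for every $\eta>0$.
It is far from being integrable.

\medskip
We shall show that the $|x|^{-2}$ law governs the full system as well, and that mass collapse is the only obstruction to it.
To formulate this we need to follow solutions beyond $T$. Let $S(t)$ be the heat semigroup on $\Omega$,
with Neumann conditions in the case of a ball.

\begin{defi}\label{def}\rm
A {\it continuation} is a pair of radial functions $u\ge0$ and $v$, of class $C^{2,1}$ in
$(\overline\Omega\setminus\{0\})\times(0,\infty)$, which satisfies (\ref{KS}) for $x\ne0$, agrees with the classical solution for $t<T$,
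and is such that
$$\alpha(t):=M-\int_\Omega u(x,t)\,dx\ \ge0$$
and
\be{duh}
v(t)=e^{-\kappa t/\tau}S(t/\tau)v_0+\frac1\tau\int_0^te^{-\kappa s/\tau}S(s/\tau)\bigl[u(t-s)+\alpha(t-s)\delta_0\bigr]\,ds.
\ee
If $\Omega=\R^n$, we also require that $\nabla v$ be bounded on $\{|x|\ge1\}\times(0,t)$ for each $t<\infty$.
\end{defi}

Thus the population at time $t$ is the measure $u(\cdot,t)\,dx+\alpha(t)\delta_0$, and all of it emits the chemical.
No energy or entropy condition is imposed. We shall see that continuations always exist. In particular, if $T<\infty$, the final profile
$U(x):=\lim_{t\to T}u(x,t)$ exists for $x\neq0$.
Throughout, $\rho_*>0$ is a small radius depending only on $n,\tau,\kappa,\Omega$, and $C_0$ is a constant
{\it depending only on $n$ and $\tau$}. Our first main result is the following alternative.

\begin{theo}\label{th1}
Assume (\ref{data}) and $T<\infty$. Then at least one of the following two assertions is true.

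\smallskip\noindent
(A) There exist $C,c>0$ such that
\be{upper}
|x|^2u(x,t)+|x|\,|\nabla v(x,t)|\le C,\qquad 0<|x|\le\rho_*,\ 0<t<T,
\ee
$u(\cdot,t)\to U$ in $L^1(B_{\rho_*})$ as $t\to T$, and
\be{two}
\frac{c}{|x|^2}\le U(x)\le\frac{C}{|x|^2},\qquad 0<|x|\le\rho_*.
\ee
(B) Every continuation satisfies $\alpha(t)>0$ for all $t>T$.

\smallskip\noindent
Moreover, (B) holds whenever $\limsup_{x\to0}|x|^2U(x)>C_0$.
\end{theo}

The upper estimates come from our second result, which describes each continuation on the whole time axis.

\begin{theo}\label{th2}
Assume (\ref{data}). Then a continuation exists. For each continuation there is a collapse time $T_c\in[T,\infty]$
with the following properties.

\smallskip\noindent
(i) We have $\alpha(t)=0$ for $t<T_c$ and $\alpha(t)>0$ for $t>T_c$. The function $\alpha$ coincides almost everywhere with a nondecreasing function.

\smallskip\noindent
(ii) There is $c>0$, depending on the data, such that
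\be{univ}
|x|^2u(x,t)+|x|\,|\nabla v(x,t)|\le C_0,\qquad 0<t<T_c,\quad 0<|x|\le c\min\{1,t,T_c-t\}^{2n}.
\ee
(iii) If $T_c=\infty$, and in particular for every global classical solution, (\ref{upper}) holds for all $t>0$
with a constant independent of $t$.
\end{theo}

We next show that collapse is caused by concentration of the initial density alone, measured by the scale invariant quantities
$$N:=\sup_{r>0}\ r^{2-n}\int_{B_r\cap\Omega}u_0,\qquad L:=\sup_{x\in\Omega,\ |x|\le1}|x|^2u_0(x).$$

\begin{theo}\label{th3}
Let $K,t_*>0$. There exists $K_1=K_1(K,t_*,n,\tau,\kappa,\Omega)$ such that, if (\ref{data}) holds,
$M+\|\nabla v_0\|_\infty\le K$ and
\be{crit}
N\ge K_1\log^2(e+L),
\ee
then $T\le T_c\le t_*$ for every continuation. If $u_0$ is radially nonincreasing, (\ref{crit}) can be replaced with $N\ge K_1$.
\end{theo}

Finally, recall that blow-up is of type I if $(T-t)\|u(t)\|_\infty$ is bounded. In this case the first branch of the alternative always holds.

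\begin{theo}\label{th4}
Assume (\ref{data}), $T<\infty$, and that blow-up is of type I. Then (A) holds and
$$u(x,t)\le C\bigl(T-t+|x|^2\bigr)^{-1},\qquad |x|\le\rho_*,\ 0<t<T.$$
\end{theo}

\section{Remarks and discussion}

\hskip3mm (i) Theorems \ref{th1} and \ref{th4} give, for $\tau>0$, counterparts of the upper bound, the lower bound and the type~I estimate in
\cite{SW}, without the monotonicity assumptions made there. For $\tau=0$, Theorem~\ref{th4} is false for general radial solutions,
by \cite{NNZ}.

\smallskip
\hskip3mm (ii) Property (B) is an analogue of complete blow-up for the nonlinear heat equation \cite{BC,GV}.
For $\tau=0$, continuations with a nondecreasing Dirac part were obtained in \cite{Fl} by comparison arguments.
For $\tau>0$, global extensions in a renormalized sense were constructed in \cite{W20a}.

\smallskip
\hskip3mm (iii) Theorem \ref{th3} applies to $u_0(x)=\lambda^n\phi(\lambda x)$ with $\lambda$ large, for any nontrivial radial
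$0\le\phi\in C_c(\R^n)$ and any fixed $v_0$, for instance $v_0\equiv0$. Such data have large positive free energy and are not covered by
\cite{W13,W20b,Miz,LZ}. For $\tau=0$, blow-up criteria in terms of $N$ can be found in \cite{BKZ}.
For global existence with data that are small in related scale invariant spaces, see \cite{LR}.

\smallskip
\hskip3mm (iv) By Theorem \ref{th2}(iii), global classical solutions stay bounded in $L^p(\Omega)$ for all $p<n/2$.
In particular they cannot collapse in infinite time.

\smallskip
\hskip3mm (v) We do not claim that (A) and (B) exclude each other, nor that continuations are unique.
Assertion (B) gives no information on $\alpha$ at the time $T$ itself. We have not determined the best value of $C_0$,
and radial symmetry is used in an essential way.

\smallskip
\hskip3mm (vi) Let us describe the method. We use the mass function $m$, as in \cite{JL}, and the free energy of (\ref{KS}) (see \cite{NSY}).
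The idea of combining the dissipation of this energy with a Pohozaev-type identity is due to Winkler \cite{W13}.
The obstacle to using it at small scales is that a cutoff in the term $\int uv$ produces a flux which involves $v$ itself.
We therefore write the energy in terms of $m$ and of $w=m+r^{n-1}v_r$, which measures the deviation of $\nabla v$ from the
Newtonian field. In these variables the leading flux is linear diffusion of $w$, and a Hardy inequality controls it for all weights
decaying more slowly than a certain power. This gives an almost monotone energy at each scale (Proposition \ref{main}).
An iteration of Campanato type leads to the upper estimates. At vanishing scale the energy reduces to a negative multiple of $\alpha^2$,
and this is why collapse is irreversible.

\medskip
Section 3 contains the transformed equations, the estimates away from the origin, and the construction of continuations.
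The energy inequality is derived in Section 4. Theorems \ref{th2} and \ref{th3} are proved in Section 5, and Theorems \ref{th1} and \ref{th4} in Section 6.

\section{Preliminary results}

The local theory is standard (see \cite{BBTW,W20b}) and we only state it.

\begin{prop}\label{loc}
Under (\ref{data}), problem (\ref{KS}) has a unique maximal classical solution such that $u$ and $\nabla v$ are bounded
on $\Omega\times(0,t)$ for each $t<T$. It is radial, $u>0$ for $t>0$, and $\int_\Omega u(t)=M$.
The function $u$ is continuous up to $t=0$, and $\nabla v(t)\to\nabla v_0$ in $L^2_{loc}$ as $t\to0$. If $T<\infty$, then $u$ is unbounded.
\end{prop}

From now on $(u,v)$ is a continuation. By parabolic regularity and the strong maximum principle, it is smooth and $u>0$ for $r=|x|>0$, $t>0$.
With $\omega=|S^{n-1}|$, set
$$a(t)=\frac{\alpha(t)}\omega,\qquad m(r,t)=a(t)+\int_0^rs^{n-1}u(s,t)\,ds,\qquad q=r^{n-1}v_r,\qquad w=m+q.$$
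Integrate the first equation in (\ref{KS}) over $\Omega\setminus B_r$ (with a cutoff at infinity if $\Omega=\R^n$) and differentiate the second one.
Writing $\cL=\partial_r^2-\frac{n-1}r\partial_r$, we get
\be{mq}
m_t=\cL m-v_rm_r=r^{n-1}u_r-qu,\qquad \tau q_t=\cL w-\kappa q,\qquad r>0,\ t>0.
\ee
We often write $dm$ for $m_r\,dr=r^{n-1}u\,dr$. This measure does not include the atom.
We require $8\rho_*\le\min\{1,R_\Omega\}$ and $\kappa\rho_*^2\le1$; the number $\kappa\rho_*^2$ will be decreased once more in Proposition~\ref{main}.

\medskip
We use two linear estimates. First, the kernel $\Gamma$ of $S(s)$ satisfies
\be{gauss}
|\nabla_x\Gamma(x,y,s)|\le Cs^{-(n+1)/2}e^{-c|x-y|^2/s},\quad s>0,\qquad\hbox{and}\qquad \|\nabla S(s)v_0\|_\infty\le\|\nabla v_0\|_\infty
\ee
(for balls see, e.g., \cite{WY}). Let $\nu\ge0$ be a radial measure of total mass $|\nu|$, and let $\hat\nu$ be its image under $x\mapsto|x|$.
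The mean of $e^{-c|x-y|^2/s}$ over the sphere $|x|=r$ is at most $C\min\{1,(\sqrt s/r)^{n-1}\}$. Since $|x-y|\ge||x|-|y||$, it follows that
$$r^{n-1}|\nabla S(s)\nu|(r)\le\frac Cs\min\Bigl\{1,\Bigl(\frac r{\sqrt s}\Bigr)^{n-1}\Bigr\}\int e^{-c(r-r')^2/s}\,d\hat\nu(r').$$
Minkowski's inequality then gives
\be{kern}
\Bigl(\frac1r\int_{r/2}^r\bigl|z^{n-1}\nabla S(s)\nu(z)\bigr|^4dz\Bigr)^{1/4}\le\frac{|\nu|}{r^2}\,k\Bigl(\frac s{r^2}\Bigr),
\qquad k(s)=C\min\{s^{-7/8},s^{-(n+1)/2}\}.
\ee
Note that $k\in L^1(0,\infty)$.

Second, let $z_t=z_{rr}-bz_r$ in $(r_0-\lambda,r_0+\lambda)\times(t_0-\lambda^2,t_0]$, with $\lambda^{3/4}\sup_t\|b(t)\|_{L^4}\le B$. Then
\be{grad}
|z_r(r_0,t_0)|\le C_B\,\lambda^{-1}\sup|z|.
\ee
This follows by scaling from the $W^{2,1}_4$ estimate in one space dimension \cite[Chapter IV]{LSU}.
It remains true if the cylinder is cut by a lateral boundary on which $z$ is constant.
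If it is cut by $\{t=0\}$, one adds $C_B\sup|z_r(\cdot,0)|$ to the right-hand side (subtract a caloric extension of the initial values).

\begin{lem}\label{apr}
Let $K\ge M+\|\nabla v_0\|_\infty$, and let $C_K$ denote constants depending only on $K,n,\tau,\kappa,\Omega$.

\smallskip\noindent
(i) $\displaystyle\frac1r\int_{r/2}^rq^4(s,t)\,ds\le C_K$ for $0<r\le 8\rho_*$ and $t\ge0$.

\smallskip\noindent
(ii) $u(r,t)\le C_K\bigl(\min\{r,1\}^{1-3n}+\sup_{r/2\le s\le2r}u_0(s)\bigr)$ for $r>0$, $t\ge0$.
Also, $\nabla v$ is bounded on $\{|x|\ge\delta\}\times(0,\infty)$ for each $\delta>0$.

\smallskip\noindent
(iii) For each $t_1<\infty$, $\ \displaystyle\int_0^{t_1}\frac1r\int_{r/2}^rw^2(s,t)\,ds\,dt\to0$ as $r\to0$.
\end{lem}

\proof
Assertion (i) follows from (\ref{duh}), (\ref{gauss}) and (\ref{kern}).
The same formulas bound the $L^4$ norm of $v_r$ by $C_K\min\{r,1\}^{1-n}$ on any subinterval of $(r/2,2r)$ of length at most $1$.
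We may thus apply (\ref{grad}) to $z=m$, with $b=\frac{n-1}r+v_r$ and $\lambda=\frac14\min\{r,1\}^{2n}$.
Since $0\le m\le M/\omega$, this gives the bound on $u=r^{1-n}m_r$. The bound on $\nabla v$ follows from (\ref{duh}) and (\ref{gauss}),
upon splitting the source into its parts inside and outside $B_{\delta/2}$.

To prove (iii), fix $\delta>0$ and split the source in (\ref{duh}) into the atom, the restriction of $u$ to $B_\delta$, and the remainder.
By (\ref{gauss}), the remainder and $v_0$ contribute $O(r^{n-1})$ to $q$ as $r\to0$.
By (\ref{kern}) and Young's convolution inequality, the restriction of $u$ contributes at most $C\|m(\delta,\cdot)-a\|^2_{L^2(0,t_1)}$ to the
mean square of $q$, and this tends to $0$ with $\delta$. The atom contributes
$$-\int_0^tk_r(s)\,a(t-s)\,ds,\qquad k_r(s)=-\omega\tau^{-1}e^{-\kappa s/\tau}r^{n-1}\partial_r\Gamma(r,0,s/\tau).$$
By (\ref{gauss}), $k_r$ is bounded in $L^1(0,\infty)$, and it tends to $0$ in $L^1(\eps,\infty)$ for each $\eps>0$.
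Its integral tends to $1$, because the time integral of the Gaussian is the Newtonian potential and because $\Gamma(\cdot,0,\cdot)$ differs from the Gaussian by a
function which is smooth near the origin. So the contribution of the atom tends to $-a$ in $L^2(0,t_1)$.
Since $m(r,\cdot)\to a$ in $L^2(0,t_1)$, assertion (iii) follows.
\qed

\begin{prop}\label{exist}
Under (\ref{data}), there exists a continuation.
\end{prop}

\proof
We may assume $T<\infty$. For small $\eps>0$, let $\chi_\eps$ be a smooth radial function with values in $[0,1]$, equal to $0$ on $B_\eps$ and to $1$ outside $B_{2\eps}$.
Follow the classical solution until time $T-\eps$, and from then on replace $u\nabla v$ with $\chi_\eps u\nabla v$.
The proof of Lemma~\ref{apr}(i)(ii) applies to the resulting solution $(u_\eps,v_\eps)$, with constants independent of $\eps$.
Hence $\chi_\eps\nabla v_\eps$ is bounded, so that $u_\eps$ is bounded on bounded time intervals and the solution is global.

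By parabolic estimates, a subsequence converges in $C^{2,1}_{loc}((\overline\Omega\setminus\{0\})\times(0,\infty))$ to some $(u,v)$.
No mass escapes to infinity, since the drift is uniformly bounded there. Therefore $u_\eps(t)\rightharpoonup u(t)+\alpha(t)\delta_0$ for each $t$,
with $\alpha(t)=M-\int_\Omega u(t)\ge0$. Formula (\ref{duh}) follows by dominated convergence.
\qed

The last lemma of this section converts scale invariant mass bounds into pointwise bounds.

\begin{lem}\label{local}
Let $0<r\le\rho_*$, $t>r^2$ and $Q=\{r/2<|x|<2r\}\times(t-r^2,t]$. If $m\le Ar^{n-2}$ in $Q$ and $\iint_Q|\nabla v|\le Ar^{n+1}$,
then $r^2u(r,t)+r|v_r(r,t)|\le C(n,\tau,A)$.
\end{lem}

\proof
Problem (\ref{KS}) is invariant under $(u,v)\mapsto(r^2u,v)(rx,r^2t)$, with $\kappa$ replaced by $\kappa r^2\le1$, so we may take $r=1$.
Write $v=v_1+v_2$, where $v_1$ solves $\tau\partial_tv_1=\Delta v_1-\kappa v_1+u{\bf 1}_Q$ in $\R^n$ and vanishes at time $t-1$.
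By (\ref{kern}), $\partial_rv_1$ is bounded in $L^\infty_tL^4_r$ on $Q$.
The field $\nabla v_2$ solves the homogeneous equation in $Q$ and is bounded in $L^1(Q)$, hence it is bounded on smaller cylinders.
Now (\ref{grad}) bounds $m_r$, that is $u$, on a smaller cylinder. By (\ref{gauss}), this in turn bounds $\nabla v_1$ at $(1,t)$.
\qed

\section{A localized energy inequality}

In this section, $C$ and $c$ depend only on $n$ and $\tau$. Set $p=r^2u$ and $\mu(r,t)=m(r,t)-a(t)$. Omitting the time variable, define
\begin{eqnarray*}
D(r)&=&\sup_{0<s\le r}w^2+\int_0^r\frac{s\,m_t^2}{u}\,ds,\\
X(r)&=&D(r)+\sup_{0<s\le r}s^{2n-2}u+m^2(r)-a^2,\\
H(r)&=&r^{n-2}\Bigl(\mu(r)+\int_{r/2}^r\log^2p\ dm\Bigr).
\end{eqnarray*}
Here $D$ will be controlled by the dissipation, $X$ is the quantity that we wish to estimate, and $H$ collects the error terms.
All three scale like $r^{2n-4}$. The function $X$ is nondecreasing in $r$.
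The first lemma is a Pohozaev-type inequality at a fixed time.

\begin{lem}\label{poh}
For $t>0$, $0<r\le8\rho_*$ and $\eps>0$, we have
\be{XD}
X(r)\le C\bigl(D(r)+r^{n-2}\mu(r)\bigr)\le C\bigl(D(r)+H(r)\bigr)
\ee
and
\be{HX}
H(r)\le\eps X(r)+C_\eps\,\frac{r^{2n-4}}{1+a\,r^{2-n}}.
\ee
\end{lem}

\proof
Multiplying the first equation in (\ref{mq}) by $r^{n-1}$ and using $q=w-m$, we find
\be{pid}
\partial_r\Bigl(r^{2n-2}u+\frac{m^2}2\Bigr)=w\,m_r+r^{n-1}m_t+2(n-1)r^{n-2}m_r.
\ee
Since $u\in L^1$, we have $\liminf_{r\to0}r^{2n-2}u=0$, so (\ref{pid}) may be integrated from $0$ whenever $D(r)<\infty$.
The set $\{s\le r:\ m(s)<2|w(s)|\}$ has $dm$-measure at most $2\sup_{(0,r]}|w|$. Hence
$$\int_0^r|w|\,dm\le\frac12\int_0^rm\,dm+2\sup_{(0,r]}w^2\le\frac14\bigl(m^2(r)-a^2\bigr)+2D(r).$$
By Young's inequality, $\int_0^rs^{n-1}|m_t|\,ds\le D(r)+r^{n-2}\mu(r)$. Consequently,
$$r^{2n-2}u(r)+\frac14\bigl(m^2(r)-a^2\bigr)\le3D(r)+(2n-1)r^{n-2}\mu(r).$$
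The right-hand side is nondecreasing in $r$, and (\ref{XD}) follows.

For (\ref{HX}) we may take $r=1$, by scaling. Since $\mu(\mu+2a)=m^2-a^2\le X$, we have $\mu\le X^{1/2}$ and $a\mu\le X$.
On $[1/2,1]$ we have $p\le CX$ and $dm=s^{n-3}p\,ds$. Using $p\log^2p\le C\sqrt p$ for $p\le1$ and $\log^2p\le Cp^{1/4}$ for $p\ge1$, we obtain
$$H\le C\bigl(\mu+\mu^{1/2}+\mu X^{1/4}\bigr).$$
In particular $H\le C(1+X^{3/4})$, which gives (\ref{HX}) for $a$ in any bounded range.
If $a\ge1$, then $\mu\le X^{3/4}a^{-1/2}$ and $\mu\le X/a$, so that $H\le Ca^{-1/2}X+C(X/a)^{1/2}$. This gives (\ref{HX}) for $a$ large.
\qed

Fix a smooth nonincreasing function $\zeta$, equal to $1$ on $[0,1/4]$ and to $0$ on $[1/2,\infty)$. For $0<\rho\le R\le8\rho_*$, let
$$g(r)=\min\bigl\{(\rho/r)^{1/8},\,(\rho/r)^{n-1/2}\bigr\},\qquad G(r)=\zeta(r/R)\,g(r).$$
Our localized energy is
\be{E}
E(t)=\int_0^\infty G^2e\,dr,\qquad\hbox{where}\quad e=\frac r2\,(w^2-m^2)+r^nm_r(\log p-1).
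\ee
Set $\Lambda=\log(e+L)$, where for once $e$ is Euler's number. By Lemma~\ref{apr}(ii), $\log p\le C_K(\Lambda+|\log r|)$ for $r\le4\rho_*$.
Since $p\log^2p$ is bounded for $p\le1$, this yields
\be{crude}
\int_0^rs^{n-2}(1+\log^2p)\,dm\le C_K\Lambda^2r^{1/2},\qquad 0<r\le4\rho_*,\ t\ge0.
\ee
By (\ref{crude}) and Lemma~\ref{apr}(i), the function $E$ is well defined and bounded. By Proposition~\ref{loc}, it is continuous at $t=0$.

\begin{lem}\label{raw}
In the sense of distributions on $(0,\infty)$,
\be{rawineq}
\begin{array}{rcl}
\displaystyle E'+c\int_0^{R/4}g^2D\dr&\le&\displaystyle C\int_0^{R/2}g^2r^{n-2}(1+\log^2p)\,dm\\[4mm]
&&\displaystyle+\ C\kappa\int_0^{R/2}g^2r\,m|w|\,dr+\frac{Cg^2(R)}R\int_{R/4}^{R/2}w^2\,dr.
\end{array}
\ee
Moreover, for every $R\le\rho_*$ and every bounded interval $I\subset(0,\infty)$,
\be{top}
\int_IX(R,t)\,dt\le C_K\Lambda^2\bigl(|I|+R^2\bigr).
\ee
\end{lem}

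\proof
We have $\frac12\partial_t(w^2-m^2)=wq_t+qm_t$. By (\ref{mq}), $q=r^{n-1}(\partial_r\log p-2/r)-m_t/u$. Therefore
\be{eloc}
e_t=\frac r\tau\,w\,\cL w-\frac\kappa\tau\,rqw-\frac{r\,m_t^2}u+r^n\partial_r(m_t\log p)-2r^{n-1}m_t.
\ee
Write $\partial=r\partial_r$, so that $r^2\cL=\partial^2-n\partial$. For any Lipschitz function $F$ with compact support in $r>0$,
integration by parts gives
\be{hardy}
-\int F^2r\,w\,\cL w\,dr=\int\Bigl[\bigl(\partial(Fw)\bigr)^2-\bigl((\partial F)^2+nF\,\partial F\bigr)w^2\Bigr]\dr.
\ee
Where $\partial F=-kF$, the bracket equals $F^2\bigl[(\partial w-kw)^2+k(n-k)w^2\bigr]$.
This is nonnegative for $k=0$, and at least $cF^2\bigl((\partial w)^2+w^2\bigr)$ for $k=\frac18$ and $k=n-\frac12$.

After multiplication by $F^2$, the last two terms of (\ref{eloc}) integrate to
$$-\int\bigl[(nF^2+2F\,\partial F)\log p+2F^2\bigr]r^{n-1}m_t\,dr,$$
which by Young's inequality is at most
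$$\frac12\int F^2\,\frac{r\,m_t^2}u\,dr+C\int\bigl(F^2+(\partial F)^2\bigr)r^{n-2}(1+\log^2p)\,dm.$$
Also, $-qw\le m|w|$.

Now take $F=\zeta(r/R)\,g(\max\{r,\eps\})\,(1-\zeta(r/\eps'))$ with $\eps'<\eps<\rho/4$, and integrate against a nonnegative test function of $t$.
The terms due to the innermost cutoff tend to $0$ as $\eps'\to0$, by Lemma~\ref{apr}(iii) and (\ref{crude}).
We then let $\eps\to0$, using monotone convergence for the dissipation, and Lemma~\ref{apr}(i) and (\ref{crude}) for the other terms.
This gives (\ref{rawineq}), with the integral on the left replaced by
$$J=\int_0^{R/4}g^2\Bigl((\partial w)^2+w^2+\frac{r^2m_t^2}u\Bigr)\dr.$$
If $J<\infty$, then $\liminf_{r\to0}w^2=0$, so that $\sup_{(0,r]}w^2\le\int_0^r((\partial w)^2+w^2)\,ds/s$.
Since $\int_s^\infty g^2\,dr/r\le4g^2(s)$, Fubini's theorem gives $\int_0^{R/4}g^2D\,dr/r\le CJ$. This proves (\ref{rawineq}).

Finally, apply (\ref{rawineq}) with both $\rho$ and $R$ replaced by $8R$. By Lemma~\ref{apr}(i) and (\ref{crude}),
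the right-hand side is at most $C_K\Lambda^2$, and $|E|\le C_K\Lambda^2R^2$. The integral on the left is at least $cD(R)$.
Integrating in time and using (\ref{XD}), we obtain (\ref{top}).
\qed

We can now state the key estimate. Define
$$\Phi(z)=\int_0^\infty\min\{r^{-1/4},r^{1-2n}\}\,\frac{r^{2n-4}}{1+zr^{2-n}}\dr,\qquad z\ge0.$$
Since $\frac14<2n-4<2n-1$, the function $\Phi$ is bounded, and $\Phi(z)\to0$ as $z\to\infty$.

\begin{prop}\label{main}
Assume that $\kappa\rho_*^2$ is smaller than a suitable constant depending only on $n$ and $\tau$. Then, for $0<\rho\le R\le\rho_*$,
\be{mono}
E'+c\int_0^Rg^2X\dr\le C\rho^{2n-4}\Phi(a\rho^{2-n})+C\kappa^2a^2\rho^4+C\Bigl(\frac\rho R\Bigr)^{2n-1}X(R)
\ee
in the sense of distributions. Furthermore,
\be{Esize}
\Bigl|E+\frac{a^2}2\int_0^\infty G^2r\,dr\Bigr|\le C\int_0^Rg^2r^2X\dr+C\rho^{2n-2}.
\ee
\end{prop}

\proof
Let $Z=\int_0^Rg^2X\,dr/r$. It is locally integrable in time, by Lemma~\ref{raw}, (\ref{XD}) and the bound $\mu\le M/\omega$.
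Note that $g^2(R)=(\rho/R)^{2n-1}$. By (\ref{XD}) and the monotonicity of $X$,
$$Z\le C\int_0^{R/4}g^2D\dr+C\int_0^Rg^2H\dr+Cg^2(R)X(R).$$
By Fubini's theorem, the first term on the right of (\ref{rawineq}) is at most $C\int_0^Rg^2H\,dr/r$. The third one is at most $Cg^2(R)X(R)$.
For the second one we use
$$\kappa r^2m|w|\le\eps w^2+C_\eps\kappa^2r^4m^2\le\bigl(\eps+C_\eps\kappa^2\rho_*^4\bigr)X+C_\eps\kappa^2r^4a^2$$
and $\int_0^\infty g^2r^4\,dr/r=C\rho^4$, which holds because $2n-1>4$. Finally, by (\ref{HX}),
$$\int_0^Rg^2H\dr\le\eps Z+C_\eps\rho^{2n-4}\Phi(a\rho^{2-n}).$$
Choosing first $\eps$ and then $\kappa\rho_*^2$ small, we absorb the multiples of $Z$ and obtain (\ref{mono}).

By (\ref{E}) and Fubini's theorem, the left-hand side of (\ref{Esize}) is at most $C\int_0^Rg^2r^2(X+H)\,dr/r$.
Since $H\le X+Cr^{2n-4}$ and $2n-2<2n-1$, this proves (\ref{Esize}).
\qed

\section{Upper estimates and collapse: proof of Theorems \ref{th2} and \ref{th3}}

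\noindent{\sc Proof of Theorem \ref{th2}.}
Existence was shown in Proposition~\ref{exist}. Given a continuation, let
$$T_c=\sup\{t>0:\ a=0\ \hbox{ a.e. in }(0,t)\}\ \ge\ T.$$

\step{1}{Irreversibility.}
Fix $R=\rho_*$, divide (\ref{mono}) and (\ref{Esize}) by $\rho^2$, and let $\rho\to0$.
For a.e.\ $t$ we have $\int_0^Rg^2X\,dr/r<\infty$, hence $X(r,t)\to0$ as $r\to0$.
Also $X(r,t)\le X(R,t)$, which is locally integrable in $t$ by (\ref{top}).
Substituting $r=\rho z$ in (\ref{Esize}), we deduce by dominated convergence that
$$\rho^{-2}E\to-c_1a^2\quad\hbox{in }L^1_{loc}(0,\infty),\qquad c_1=\frac12\int_0^\infty\min\{z^{-1/4},z^{1-2n}\}\,z\,dz.$$
The function $\rho^{2n-6}\Phi(a\rho^{2-n})$ is bounded, and it tends to $0$ wherever $a>0$.
The other two terms on the right of (\ref{mono}) are $o(\rho^2)$ in $L^1_{loc}$. Therefore
$$(a^2)'\ge-C\,{\bf 1}_{\{a=0\}}\quad\hbox{in the sense of distributions.}$$
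So $a^2$ agrees a.e.\ with a function of locally bounded variation, and the singular part of its derivative is nonnegative.
The absolutely continuous part is nonnegative a.e.\ on $\{a>0\}$, and it vanishes a.e.\ on the level set $\{a=0\}$.
Hence $a$ agrees a.e.\ with a nondecreasing function $\tilde a$, which is positive on $(T_c,\infty)$.
Since $a=\inf_{r>0}m(r,\cdot)$ is upper semicontinuous, $a(t)\ge\tilde a(t+)>0$ for every $t>T_c$.

\step{2}{Iteration over the scales.}
Fix $t_0\in(0,T_c)$ and let $R_0=\min\{\rho_*,\sqrt{t_0},\sqrt{T_c-t_0}\}$. For $r\le R_0$, set
$$I_r=(t_0-r^2,t_0+r^2),\qquad y(r)=r^{2-2n}\int_{I_r}X(r,t)\,dt.$$
Note that $a=0$ a.e.\ in $I_{R_0}$. Let $R\le R_0$ and $\rho=\lambda R$, with $\lambda\le1/2$.
Test (\ref{mono}) with $\psi(t)=\zeta^n(|t-t_0|/2R^2)$, which is supported in $\overline{I_R}$ and equals $1$ on $I_\rho$.
By Young's inequality, $r^2|\psi'|\le\eps\psi+C_\eps(r/R)^{2n}$. Since $g^2\le(\rho/r)^{2n-1}$, (\ref{Esize}) gives
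$$|\psi'E|\le C\eps\,\psi\int_0^Rg^2X\dr+C_\eps\lambda^{2n-1}X(R)+C\rho^{2n-2}|\psi'|.$$
For small $\eps$, the first term is absorbed by the left-hand side of (\ref{mono}). Since $\int_\rho^{2\rho}g^2X\,dr/r\ge cX(\rho)$, we obtain
$$\int_{I_\rho}X(\rho,t)\,dt\le C\lambda^{2n-1}\int_{I_R}X(R,t)\,dt+CR^2\rho^{2n-4},$$
that is,
\be{rec}
y(\lambda R)\le C\lambda\,y(R)+C\lambda^{-2}.
\ee
Fix $\lambda=\lambda(n,\tau)$ such that $C\lambda\le\lambda^{1/2}$, and iterate. Intermediate radii are handled by the monotonicity of $X$.
We find
\be{ydecay}
y(r)\le C+C(r/R_0)^{1/2}y(R_0),\qquad 0<r\le R_0,
\ee
with $C=C(n,\tau)$. By (\ref{top}), $y(R_0)\le C_K\Lambda^2R_0^{4-2n}$. Hence
\be{ybound}
y(r)\le C(n,\tau)\qquad\hbox{for}\quad 0<r\le c\min\{1,t_0,T_c-t_0\}^{2n},
\ee
where $c>0$ depends on the data.

\step{3}{From time averages to a fixed time.}
We claim that
\be{fixed}
m(r/2,t_0)\le Cr^{n-2}\bigl(1+y(r)\bigr)^{2/3},\qquad 0<r\le R_0.
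\ee
By scaling we may take $r=1$. Let $\chi(s)=\zeta(s/2)$ and
$$f(t)=a(t)+\int\chi^2\,dm=-\int(\chi^2)_s\,m\,ds.$$
The second expression shows that $f$ is $C^1$. By the Cauchy-Schwarz inequality,
$$|f'|\le C\Bigl(\int_{1/2}^1\chi^2\,dm\Bigr)^{1/2}\Bigl(\int_{1/2}^1\frac{m_t^2}{m_s}\,ds\Bigr)^{1/2}\le Cf^{1/2}X(1)^{1/2}.$$
Moreover, $f\le m(1,\cdot)\le X(1)^{1/2}$ for a.e.\ $t\in I_1$. Averaging over $(t_0,t_0+\delta)$ with $\delta\le1$, we get
$$f(t_0)^{1/2}\le\bigl(y(1)/\delta\bigr)^{1/4}+C\bigl(\delta\,y(1)\bigr)^{1/2}.$$
The choice $\delta=(1+y(1))^{-1/3}$ yields (\ref{fixed}).

\step{4}{Conclusion.}
By (\ref{ybound}) and (\ref{fixed}), $m(r,t)\le Cr^{n-2}$ in a region of the form stated in (\ref{univ}).
In particular $a(t)=0$ for every $t<T_c$, and together with Step 1 this proves (i).
Next, $|q|\le|w|+m\le2X^{1/2}$ for $t<T_c$, so (\ref{ybound}) gives $\iint_Q|\nabla v|\le Cr^{n+1}$ on the cylinders $Q$ of Lemma~\ref{local}.
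These constants depend only on $n$ and $\tau$. After decreasing $c$, assertion (ii) thus follows from Lemma~\ref{local}.
Assertion (iii) follows from (ii), from Lemma~\ref{apr}(ii), and from the boundedness of $u$ and $\nabla v$ for small times.
\qed

\medskip
\noindent{\sc Proof of Theorem \ref{th3}.}
Assume that $T_c>t_*$ for some continuation. We shall prove that $N\le C\Lambda^2$, where now $C$ may depend on $K,t_*,n,\tau,\kappa,\Omega$.

We repeat Steps 2 and 3 above with $t_0=0$, $R_0=\min\{\rho_*,\sqrt{t_*}\}$ and $I_r=(0,r^2)$.
The only change is that testing (\ref{mono}) with $\psi$ now produces the additional term $E(0)$.
At $t=0$ we have $|q|\le Kr^{n-1}$, $m\le CNr^{n-2}$ and $\log p\le\Lambda$ for $r\le\rho_*$. Since $w^2-m^2=q^2+2qm$, it follows that
$$E(0)\le C(1+N)\Lambda\int_0^\infty g^2r^{2n-2}\dr\le C(1+N)\Lambda\,\rho^{2n-2}.$$
Thus (\ref{rec}) holds with $C(1+N)\Lambda$ added to its right-hand side. By (\ref{top}), $y(R_0)\le C\Lambda^2$, and the iteration gives
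$$y(r)\le C(\Lambda^2+N\Lambda),\qquad 0<r\le R_0.$$
We use (\ref{fixed}) for radii up to $R_0/2$ and the bound $M\le K$ for larger radii. This gives
$$N\le C(\Lambda^2+N\Lambda)^{2/3},$$
whence $N\le C\Lambda^2$. This contradicts (\ref{crit}) if $K_1$ is large.
If $u_0$ is radially nonincreasing, then $L\le C(n)N$, so (\ref{crit}) holds as soon as $N$ is large enough.
\qed

\section{Lower estimate: proof of Theorems \ref{th1} and \ref{th4}}

The lower bound on the final profile is a consequence of the upper bound.

\begin{prop}\label{low}
Assume (\ref{data}), $T<\infty$ and (\ref{upper}). Then assertion (A) holds.
\end{prop}

\proof
The upper bound on $U$ and the convergence in $L^1$ follow from (\ref{upper}) by dominated convergence.
Since $U$ is positive and continuous for $x\ne0$, it remains to rule out a sequence $r_j\to0$ with
\be{contra}
r_j^2\,U(r_j)\to0.
\ee
Let $K_2$ be the constant in (\ref{upper}), and set $h(r,t)=r^{2-n}m(r,t)\le K_2$.
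By (\ref{upper}) and parabolic estimates, the rescaled functions $\bigl(\lambda^2u,\lambda\nabla v\bigr)(\lambda x,t_1+\lambda^2t)$ with $t_1\le T$
are locally compact in smooth norms on $\{x\ne0\}$, up to $t=0$.

\step{1}{Small mass implies a weak drift.}
We claim that there exist $A\ge4$ and $\eps_0>0$ such that, whenever $Ar\le\rho_*$ and $(Ar)^2<t<T$,
\be{weak}
h(Ar,\cdot)\le\eps_0\ \hbox{ on }[t-(Ar)^2,t]\quad\Longrightarrow\quad r|v_r(r,t)|\le\frac12.
\ee
Indeed, fix $A$ and consider a sequence of counterexamples with $\eps_0\to0$. Rescale so that $Ar=1$ and $t=0$.
Then $u\to0$ in $L^1(B_1\times(-1,0))$. Along a subsequence, $\nabla v$ converges to a field $V$ with $|V|\le K_2/|x|$,
which solves $\tau V_t=\Delta V-\kappa'V$ in $B_1\times(-1,0)$ for some $\kappa'\in[0,1]$.
By interior estimates, $|V(x,0)|\le CK_2$ in $B_{1/2}$, with $C$ independent of $A$.
At $|x|=1/A$ we get $\frac12\le CK_2/A$, which is false for large $A$.

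\step{2}{Smallness at the scale $r_j$.}
Assume (\ref{contra}) and rescale by $r_j$ about $(0,T)$. Any limit of $u$ is a nonnegative solution of a linear parabolic equation in
$(\R^n\setminus\{0\})\times(-\infty,0]$, and it vanishes at $|x|=1$, $t=0$. By the strong maximum principle it vanishes identically.
In view of (\ref{upper}), it follows that, for each $\delta>0$,
\be{small}
\sup\bigl\{h(r,t):\ \delta r_j\le r\le r_j,\ T-2r_j^2\le t<T\bigr\}\to0.
\ee

\step{3}{Smallness at all smaller scales.}
We claim that, for large $j$,
\be{sigma}
h<\eps_0\quad\hbox{in}\quad\Sigma_j=\bigl\{(r,t):\ 0<r\le r_j,\ T-r_j^2-r_jr\le t<T\bigr\}.
\ee
Otherwise, along a subsequence, we can choose $(s_j,t_j)\in\Sigma_j$ such that $h(s_j,t_j)\ge\eps_0$ and $h<\eps_0$ in $\Sigma_j\cap\{r\ge2s_j\}$.
By (\ref{small}), $s_j/r_j\to0$. Rescale by $s_j$ about $(0,t_j)$.
Since $r_js_j\gg s_j^2$, every compact subset of $\{r\ge2,\ t\le0\}$ is eventually contained in the image of $\Sigma_j$.
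Using (\ref{weak}), we obtain in the limit a solution of $m_t=\cL m-v_rm_r$ in $(0,\infty)\times(-\infty,0]$ such that
$$m(1,0)\ge\eps_0,\qquad 0\le m\le K_2r^{n-2},\qquad r|v_r|\le b(r).$$
Here $b$ is a bounded continuous function with $b=\frac12$ for $r\ge3$. For $\delta\in(0,1)$, let
$$\phi(r)=\int_\delta^r\exp\Bigl(\int_1^s\frac{n-1-b(z)}z\,dz\Bigr)ds.$$
Then $\cL\phi-v_r\phi_r\le0$, and $\phi$ grows like $r^{n-1/2}$. Given $\eta>0$, we therefore have
$$m\le K_2\delta^{n-2}+\eta\phi$$
at $r=\delta$ and at $r=R$, for all $t\le0$ and all large $R$.
On $(\delta,R)$ the solution and the coefficients are bounded for all negative times, so the influence of data at time $-t_1$
decays exponentially as $t_1\to\infty$. By the maximum principle, the inequality thus holds for $\delta<r<R$.
Letting $\eta\to0$ and then $\delta\to0$, we get $m(1,0)=0$, a contradiction.

\step{4}{Conclusion.}
By (\ref{sigma}) and (\ref{weak}), there exist $r_0>0$ and $t_0<T$ such that $r|v_r|\le\frac12$ in $(0,r_0]\times[t_0,T)$.
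In this region $r^{n-1/2}$ is a supersolution of the first equation in (\ref{mq}). Since $m(0,t)=0$ and $u(t_0)$ is bounded,
comparison gives $m\le Cr^{n-1/2}$. Applying (\ref{grad}) with $\lambda=r/2$, we obtain $u\le Cr^{-1/2}$ for small $r$ and $t$ close to $T$.

Together with Lemma~\ref{apr}(ii), this bounds $u(t)$ in $L^{\sigma}(\Omega)$ for some $\sigma>n$, uniformly for $t<T$.
Then $\nabla v$ is bounded by (\ref{duh}), and so $u$ is bounded on $\Omega\times(0,T)$. This contradicts Proposition~\ref{loc}.
\qed

\medskip
\noindent{\sc Proof of Theorem \ref{th1}.}
Suppose that (B) fails. By Theorem~\ref{th2}(i), some continuation has $T_c>T$.
Then (\ref{upper}) follows from (\ref{univ}), from Lemma~\ref{apr}(ii), and from the boundedness of $u$ and $\nabla v$ for $t\le T/2$.
Hence (A) holds, by Proposition~\ref{low}. Moreover, (\ref{univ}) at $t=T$ gives $\limsup_{x\to0}|x|^2U(x)\le C_0$.
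\qed

\medskip
\noindent{\sc Proof of Theorem \ref{th4}.}
By (\ref{duh}) and the type I bound,
\be{gradv}
\|\nabla v(t)\|_\infty\le C+C\int_0^t(t-s)^{-1/2}(T-s)^{-1}\,ds\le C(T-t)^{-1/2}.
\ee
Let $r>0$ be small. For $t\le T-r^2$, the type I bound gives $m(s,t)\le Cs^nr^{-2}$. For $T-r^2\le t<T$, let
$$\overline m(s,t)=C_1r^{n-2}\exp\Bigl(\frac sr+\int_{T-r^2}^t\bigl(r^{-2}+r^{-1}\|\nabla v(t')\|_\infty\bigr)dt'\Bigr).$$
This is a supersolution of the first equation in (\ref{mq}), in the variables $(s,t)$. If $C_1$ is large, independently of $r$, then
$\overline m\ge m$ at $t=T-r^2$, at $s=0$ and at $s=\rho_*$. Hence $m\le\overline m$ for $s\le\rho_*$.
By (\ref{gradv}), the time integral in the definition of $\overline m$ is bounded. Therefore $m(2r,t)\le Cr^{n-2}$ for all $t<T$.

By (\ref{gradv}) again, $\iint_Q|\nabla v|\le Cr^{n+1}$ on the cylinders of Lemma~\ref{local}. That lemma gives (\ref{upper}) for small $|x|$ and $t\ge T/2$.
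The remaining range is covered by Lemma~\ref{apr}(ii) and Proposition~\ref{loc}.
Assertion (A) now follows from Proposition~\ref{low}, and the space-time estimate follows by combining (\ref{upper}) with the type I bound.
\qed

\end{document}
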